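\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ue}{\mathrm{e}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fJ}{\mathfrak{J}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title{A Weyl inequality for forms in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the exponential sum $\sum_x\ue(\alpha F(x))$ over a box of side $P$, where $F$ is an integer polynomial of degree $d$ whose leading form has singular locus of codimension $\rho$. Birch's inequality of 1962 saves about $\rho/2^d$ in the exponent of $P$. We improve the exponential dependence on $d$. Up to a factor $O(d)$, the number $2^d$ is replaced by $2^{3d/4}$ for every $\alpha$ of irrationality exponent $2$, and by $2^{d/2}$ for almost every $\alpha$. As an application, we obtain an asymptotic formula for the inequality $|F(x)-\theta G(y)-\mu|<\eta$, with $\theta$ an algebraic irrational, for all nonsingular forms $F,G$ of large degree $d$ in at least $1.69^d$ variables each.
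\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\bZ[x_1,\dots,x_n]$ have degree $d$, and let $\cB\subseteq[-1,1]^n$ be a fixed box with sides parallel to the axes. Many counting problems for $F$ depend on cancellation in
\[
S_F(\alpha)=\sum_{x\in P\cB\cap\bZ^n}\ue(\alpha F(x))
\]
when $\alpha$ is far from the rationals of small denominator. How much is known depends on the shape of $F$:
\begin{itemize}
\item $n=1$: Weyl differencing saves $P^{2^{1-d}}$, and Vinogradov's method, completed in \cite{BDG}, replaces the exponent by about $d^{-2}$;
\item $F$ diagonal: the sum factors, and the savings from the $n$ variables multiply;
\item $d=3,4$: Poisson summation and Deligne's bounds improve on Weyl differencing \cite{HB83,BHB};
\item $F$ general: the multidimensional Vinogradov method \cite{PPW} gives a saving that does not grow with $n$, while that of Birch \cite{Bi} grows linearly with $n$ but is exponentially small in $d$.
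\end{itemize}

We are concerned with the last case. Let $F_d$ be the leading form of $F$, and put
\[
\rho=\rho(F)=n-\dim\{x\in\bC^n:\nabla F_d(x)=0\},
\]
so that $\rho=n$ when $F_d$ is nonsingular. For $0<k<d/2$, define the minor arcs
\[
\fm(k)=\{\alpha\in\bR:\|r\alpha\|>P^{k-d}\text{ for all integers }1\leq r\leq P^k\}.
\]
For $k\geq d/2$ this set would be empty by Dirichlet's theorem. Birch \cite{Bi} proved that
\begin{equation}\label{eq:Birch}
S_F(\alpha)\ll P^{n-\frac{k\rho}{(d-1)2^{d-1}}+\varepsilon},\qquad\alpha\in\fm(k).
\end{equation}
The factor $2^{d-1}$ comes from applying Cauchy's inequality once for each degree removed. Browning and Prendiville \cite{BP} sharpened \eqref{eq:Birch} by mixing in van der Corput differencing. As far as we know, the exponential factor $2^d$ has remained in every published estimate for general $F$ whose saving is proportional to $\rho$. We lower it.

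\begin{theorem}\label{thm:A}
Let $8\leq k<d/2$. For all $\alpha\in\fm(k)$, we have
\begin{equation}\label{eq:main}
S_F(\alpha)\ll P^{n-\sigma\rho+\varepsilon}
\end{equation}
with $\sigma^{-1}=d\,2^{d-k/2+4}$.
\end{theorem}

This is stronger than \eqref{eq:Birch} once $k\geq19$. A number of irrationality exponent $2$, such as a real algebraic irrational, lies in $\fm(d/2-1)$ for all large $P$. For such numbers and $d\geq18$, we may therefore take $\sigma^{-1}=d\,2^{3d/4+5}$.

The recent zero-free half-plane for Dirichlet $L$-functions \cite{OA} gives the same strength already for $k=d/4$.

\begin{theorem}\label{thm:B}
Let $k<d/2$ and suppose that $\kappa=\min(k,d/4)\geq6$. Then \eqref{eq:main} holds for all $\alpha\in\fm(k)$ with $\sigma^{-1}=d\,2^{d-\kappa+6}$.
\end{theorem}

\begin{theorem}\label{thm:C}
Let $d\geq7$. For almost every $\alpha\in\bR$, the bound \eqref{eq:main} holds with $\sigma^{-1}=d\,2^{d/2+3}$ for all $F$ of degree $d$ and all $P\geq2$. Here the implied constant also depends on $\alpha$.
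\end{theorem}

We apply these bounds to Diophantine inequalities. Let $F,G$ be integral forms of degree $d$ in $n_1$ and $n_2$ variables, with boxes $\cB_1,\cB_2$. Denote by $N(P;\mu,\eta)$ the number of integer points $(x,y)\in P\cB_1\times P\cB_2$ with
\[
|F(x)-\theta G(y)-\mu|<\eta.
\]

\begin{theorem}\label{thm:D}
Let $d\geq28$, let $\theta$ have irrationality exponent $2$, and suppose that
\[
\min(\rho(F),\rho(G))\geq d^2\,2^{3d/4+8}.
\]
Then the image of Lebesgue measure on $\cB_1\times\cB_2$ under $F-\theta G$ has a continuous density $\fJ$. Uniformly for $\mu\in\bR$ and $P^{-1}\leq\eta\leq1$, we have
\[
N(P;\mu,\eta)=2\eta P^{n_1+n_2-d}\big(\fJ(\mu P^{-d})+O(P^{-1/2})\big).
\]
\end{theorem}

Note that $2^{3/4}<1.69$. By the implicit function theorem, $\fJ(0)>0$ if $F-\theta G$ has a nonsingular real zero in the interior of $\cB_1\times\cB_2$. The diagonal case of this problem goes back to Davenport and Heilbronn \cite{DH}; see \cite{Fr} for asymptotic formulae and \cite{BG} for related lattice point problems. For general $F$ and $G$, an argument based on \eqref{eq:Birch} needs $\rho\gg2^d$.

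Theorems \ref{thm:B} and \ref{thm:D} rely on the preprint \cite{OA}, while Theorems \ref{thm:A} and \ref{thm:C} do not. Without \cite{OA}, we obtain Theorem \ref{thm:D} for $d\geq36$ with the lower bound $d^2\,2^{7d/8+6}$. We do not reduce the number of variables in Birch's theorem for the equation $F=0$; see Section \ref{sec:remarks}.

The method is to approximate $\alpha$ by a fraction whose denominator is essentially a product of $j$ integers of size at most $P$. One differencing step removes one factor. After $j$ steps we are left with a polynomial of high degree to a small modulus, and this costs no further use of Cauchy's inequality. The task is then to make $j$ small.

The ingredients have a history. Heath-Brown \cite{HB10} used approximations with smooth denominators for the cubic Weyl sum at quadratic irrationals. Factorable moduli were used in Jutila's circle method by Munshi \cite{Mu}, and combined there with the $q$-analogue of van der Corput's method by Xi \cite{Xi}. The multidimensional $q$-analogue is due to Heath-Brown \cite{HB94} and was iterated by Marmon \cite{Ma}. Our exponent $3/4$ corresponds to the exponent $1/3$ in Diophantine approximation with smooth denominators \cite{Ba23}.

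\subsection*{Notation and convention}
We write $\ue(t)=\exp(2\pi it)$, and $\|t\|$ for the distance from $t$ to $\bZ$. The number $\varepsilon>0$ is arbitrarily small and may change from line to line, and $P$ is large. Implied constants may depend on the polynomials, the boxes, $k$, $\theta$, $\varepsilon$ and fixed test functions, but not on $\alpha$ or $P$. A quantity is \emph{negligible} if it is $O_A(P^{-A})$ for every $A$.

We put $\Delta_uF(x)=F(x+u)-F(x)$. For $\by=(y_1,\dots,y_j)$ with $y_\nu\in\bC^n$, we write $\partial_\by=\prod_\nu(y_\nu\cdot\nabla)$. The gradient is always taken in $x$.

\section{Background on singular loci and analytic tools}

\subsection{Singular loci}
The first lemma is a variant of Birch's diagonal argument.

\begin{lemma}\label{lm:dim}
Let $1\leq j\leq d-1$. The variety
\[
Z_j(F)=\{(x,\by)\in\bC^{(j+1)n}:\nabla\partial_\by F(x)=0\}
\]
has codimension at least $\rho$. Consequently, for every prime $p$, the proportion of $(x,\by)$ modulo $p$ with $\nabla\partial_\by F(x)\equiv0\pmod p$ is $O(p^{-\rho})$.
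\end{lemma}

\begin{proof}
The variety $Z_j(F_d)$ is defined by forms of degree $d-1$ in $(x,\by)$, so all its components contain the origin. Consider the linear space $y_1=\dots=y_j=x$, which has codimension $jn$. On it, Euler's identity turns the equations into
\[
(d-1)(d-2)\cdots(d-j)\nabla F_d(x)=0.
\]
The affine dimension theorem gives $\dim Z_j(F_d)\leq jn+n-\rho$.

The points at infinity of $Z_j(F)$ satisfy the equations of $Z_j(F_d)$, so $\dim Z_j(F)\leq\dim Z_j(F_d)$. Finally, a fixed system of integer equations defining a complex variety of dimension at most $D$ has $O(p^D)$ solutions modulo $p$.
\end{proof}

The real analogue is needed only for Theorem \ref{thm:D}.

\begin{lemma}\label{lm:sublevel}
Let $g_1,\dots,g_m$ be real forms of degree $D$ in $N$ variables whose common complex zeros have codimension at least $\rho\geq1$. Let $\Omega\subset\bR^N$ be a bounded box and $0<c<\rho/D$. Then, for all $\delta>0$,
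\[
\operatorname{vol}\{z\in\Omega:\max_\nu|g_\nu(z)|\leq\delta\}\ll\delta^c.
\]
\end{lemma}

\begin{proof}
Let $c_0$ be the log canonical threshold of the ideal $(g_1,\dots,g_m)$. De Fernex, Ein and Musta\c t\u a \cite{dFEM} proved that an ideal generated by forms of degree $D$ satisfies $c_0\geq e/D$, where $e$ is the codimension of the non-log-terminal locus at the threshold. This locus lies in the zero set of the ideal, so $c_0\geq\rho/D$.

Take a log resolution over $\bR$. Near any real point, the pull-back of $(\sum g_\nu^2)^{-c/2}\ud z$ is a bounded multiple of $\prod_\lambda|t_\lambda|^{k_\lambda-ca_\lambda}\ud t$, where $k_\lambda+1\geq c_0a_\lambda$. Since $c<c_0$, the function $(\sum g_\nu^2)^{-c/2}$ is integrable on $\Omega$. Markov's inequality completes the proof.
\end{proof}

\subsection{Analytic tools}
The next lemma is \cite[Theorem 2.2]{Ba86}.

\begin{lemma}\label{lm:Baker}
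Let $L$ be a positive integer. If $\|x_\nu\|\geq1/L$ for $1\leq\nu\leq N$, then
\[
\sum_{l\leq L}\Big|\sum_{\nu\leq N}\ue(lx_\nu)\Big|\gg N.
\]
\end{lemma}

\begin{lemma}\label{lm:bilinear}
If $(a,r)=1$ and $|\alpha-a/r|\leq r^{-2}$, then
\[
\Big|\sum_{u\leq U}\sum_{v\leq V}\beta_u\gamma_v\ue(\alpha uv)\Big|^2\ll\Big(\frac{UV}r+U+V+r\Big)\sum_u|\beta_u|^2\sum_v|\gamma_v|^2.
\]
\end{lemma}

\begin{proof}
Split the $v$ into $O(V/r+1)$ intervals of length at most $r/2$. On each of them the points $\alpha v$ are $1/(2r)$-spaced modulo $1$. Now apply Cauchy's inequality and the large sieve.
\end{proof}

We also use the mean value theorem \cite[Theorem 6.4]{Mo}: for $T\geq1$,
\begin{equation}\label{eq:MVT}
\sum_{\chi\bmod r}\int_{-T}^T\Big|\sum_{m\leq M}\beta_m\chi(m)m^{-it}\Big|^2\ud t\ll(rT+M)\sum_m|\beta_m|^2.
\end{equation}

By \cite{OA}, no Dirichlet $L$-function has a zero in $\operatorname{Re}s>7/8$. This enters only through the following lemma.

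\begin{lemma}\label{lm:primes}
Let $U\in C_c^\infty(0,\infty)$ be fixed. For $\chi\bmod r$, $t\in\bR$ and $H\geq1$, we have
\[
\sum_h\Lambda(h)\chi(h)h^{-it}U\Big(\frac hH\Big)=\mathbf 1_{\chi=\chi_0}\int_0^\infty U\Big(\frac xH\Big)x^{-it}\ud x+O\big(H^{15/16}\log(r(2+|t|))\big).
\]
\end{lemma}

\begin{proof}
Apply Mellin inversion to $-(L'/L)(s+it,\chi)$ and move the contour to $\operatorname{Re}s=15/16$. The only pole crossed is at $s=1-it$, when $\chi=\chi_0$. The new line is at distance at least $1/16$ from all zeros. Hence $(L'/L)(15/16+iy,\chi)\ll\log(r(2+|y|))$ by the usual partial fraction expansion.
\end{proof}

Finally, we recall Jutila's lemma \cite{Ju}.

\begin{lemma}\label{lm:Jutila}
Let $\cQ\subseteq[1,Q]$ be a nonempty set of integers, $\Phi=\sum_{q\in\cQ}\varphi(q)$ and $Q^{-2}\leq\delta\leq Q^{-1}$. Then
\[
\int_0^1\Big|1-\frac1{2\delta\Phi}\sum_{q\in\cQ}\ \sideset{}{^*}\sum_{b\bmod q}\mathbf 1_{\|\alpha-b/q\|\leq\delta}\Big|^2\ud\alpha\ll\frac{Q^{2+\varepsilon}}{\delta\Phi^2}.
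\]
\end{lemma}

\section{Differencing and exponential sums}

\subsection{A differencing inequality}
Let $2\leq j\leq d-1$, and let $Y,s_1,\dots,s_j$ be positive integers with $s_\nu Y\ll P$. Define $R_\by$ by
\[
\Delta_{s_1y_1}\cdots\Delta_{s_jy_j}F(x)=s_1\cdots s_jR_\by(x).
\]
The left-hand side is an integer polynomial in $x$, $\by$ and the $s_\nu$, and it vanishes whenever some $s_\nu=0$. Hence $R_\by(x)$ is also an integer polynomial in these variables. Moreover,
\begin{equation}\label{eq:R}
R_\by(x)=\int_{[0,1]^j}(\partial_\by F)\Big(x+\sum_\nu t_\nu s_\nu y_\nu\Big)\ud t.
\end{equation}
For $|x|\ll P$ and $|y_\nu|\leq Y$, it follows that
\begin{equation}\label{eq:Rder}
\partial^\gamma R_\by(x)\ll Y^jP^{d-j-|\gamma|}
\end{equation}
for every multi-index $\gamma$.

Fix $w\in C_c^\infty(\bR^n)$ with $0\leq w\leq1$ and $w=1$ on $[-1,1]^n$. Put
\[
w_\by(x)=\prod_{I\subseteq\{1,\dots,j\}}w\Big(\frac1P\Big(x+\sum_{\nu\in I}s_\nu y_\nu\Big)\Big).
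\]
This function is supported in $|x|\ll P$ and satisfies $\partial^\gamma w_\by\ll P^{-|\gamma|}$. Let $\bE_\by$ denote the average over $y_\nu=z_\nu-z_\nu'$, where all the $z_\nu,z_\nu'$ are independent and uniform in $\{0,\dots,Y-1\}^n$.

\begin{lemma}\label{lm:diff}
With this notation,
\[
\Big|\frac{S_F(\alpha)}{(P\log P)^n}\Big|^{2^j}\ll\bE_\by\Big|\frac1{P^n}\sum_{x\in\bZ^n}w_\by(x)\ue(\alpha s_1\cdots s_jR_\by(x))\Big|.
\]
\end{lemma}

\begin{proof}
Put $f_\xi(x)=w(x/P)\ue(\alpha F(x)+\xi\cdot x)$. By orthogonality,
\[
S_F(\alpha)=\int_{[0,1]^n}\sum_xf_\xi(x)\sum_{z\in P\cB\cap\bZ^n}\ue(-\xi\cdot z)\ud\xi\ll(\log P)^n\sup_\xi\Big|\sum_xf_\xi(x)\Big|.
\]
For any $f$ supported in $|x|\ll P$, we have $\sum_xf(x)=\sum_x\bE_{z_\nu}f(x+s_\nu z_\nu)$. Only $O(P^n)$ values of $x$ contribute, so Cauchy's inequality gives
\[
\Big|\frac1{P^n}\sum_xf(x)\Big|^2\ll\bE_{y_\nu}\Big|\frac1{P^n}\sum_xf(x+s_\nu y_\nu)\overline{f(x)}\Big|.
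\]
Apply this for $\nu=1,\dots,j$, starting from $f_\xi$ and using Jensen's inequality at each step. The linear phase disappears because $j\geq2$.
\end{proof}

\subsection{Factorable denominators}
We call $\alpha$ \emph{$j$-admissible at scale $P$} if there are a prime $p\asymp P^{1/d}$, positive integers $h_1,\dots,h_j\ll P/p^2$ and an integer $b$ such that
\begin{equation}\label{eq:adm}
p\nmid b,\qquad p^jh_1\cdots h_j\alpha-\frac b{p^2}\ll P^{j-d-1}.
\end{equation}
The implied constants in this definition depend only on $d$.

\begin{lemma}\label{lm:adm}
Let $2\leq j\leq d-1$. If $\alpha$ is $j$-admissible at scale $P$, then
\[
S_F(\alpha)\ll P^{n-\rho/(d2^j)+\varepsilon}.
\]
\end{lemma}

\begin{proof}
Use Lemma \ref{lm:diff} with $Y=p$ and $s_\nu=ph_\nu$. Then $\alpha s_1\cdots s_j=b/p^2+\beta$ with $\beta\ll P^{j-d-1}$. Since $p^j\ll P$, it follows from \eqref{eq:Rder} that
\[
W_\by(x)=w_\by(x)\ue(\beta R_\by(x))
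\]
satisfies $\partial^\gamma W_\by\ll P^{-|\gamma|}$.

We have $p^2\ll P^{2/3}$. By Poisson summation, the sum of $W_\by$ over any residue class modulo $p^2$ is therefore $p^{-2n}\int W_\by$, up to a negligible error. Thus, apart from a negligible term, the right-hand side in Lemma \ref{lm:diff} is
\[
\ll\bE_\by\Big|\frac1{p^{2n}}\sum_{x\bmod p^2}\ue\Big(\frac{bR_\by(x)}{p^2}\Big)\Big|.
\]

Replace $x$ by $x+pz$ and sum over $z\bmod p$. As $p\nmid b$, the quantity inside the absolute value is bounded by the proportion of $x\bmod p$ with $\nabla R_\by(x)\equiv0\pmod p$. By \eqref{eq:R}, the integer polynomial $R_\by$ equals $\partial_\by F$ when all $s_\nu=0$. Since $p$ divides every $s_\nu$, we have $R_\by\equiv\partial_\by F\pmod p$. Also $\by$ is uniformly distributed modulo $p$. By Lemma \ref{lm:dim}, the last display is $\ll p^{-\rho}\ll P^{-\rho/d}$.
\end{proof}

\subsection{Small frequencies}
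For Theorem \ref{thm:D} we also need a bound near $\alpha=0$. Here short shifts are the efficient choice.

\begin{lemma}\label{lm:small}
Let $d\geq24$ and $|\alpha|=P^{u-d}$. Uniformly for $1/4\leq u\leq d/2$, we have
\[
S_F(\alpha)\ll P^{n-\rho/(d^22^{u+2})+\varepsilon}.
\]
\end{lemma}

\begin{proof}
Put $j=\lceil u\rceil+1$ and $\lambda=1-(u-\frac18)/j$. Then $2\leq j\leq u+2$ and $1/d<\lambda\leq15/16$. Use Lemma \ref{lm:diff} with
\[
Y=\lfloor P^{1/d}\rfloor,\qquad s_1=\dots=s_j=s=\lfloor P^\lambda/Y\rfloor,
\]
so that $sY\asymp P^\lambda$. Write $\psi_\by=\alpha s^jR_\by$ and $\Psi(x,\by)=\nabla\partial_\by F_d(x)$. For $|x|\ll P$, equations \eqref{eq:R} and \eqref{eq:Rder} give
\[
\partial^\gamma\psi_\by(x)\ll P^{1/8-|\gamma|},\qquad\nabla\psi_\by(x)=C\Big(\Psi\Big(\frac xP,\frac\by Y\Big)+O(P^{-1/16})\Big),
\]
where $C=\alpha(sY)^jP^{d-j-1}$ and $|C|\asymp P^{-7/8}$.

Call $(x,\by)$ good if $|\Psi(x/P,\by/Y)|\geq1/Y$. Since $Y\leq P^{1/24}$, a good pair satisfies
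\[
P^{-7/8-1/24}\ll|\nabla\psi_\by(x)|\ll P^{-7/8}.
\]

Put $Z=P^{15/16}$ and $g_\by=w_\by\ue(\psi_\by)$. Averaging over translations, we have
\[
\sum_xg_\by(x)\ll\sum_{|x|\ll P}\Big|\frac1{Z^n}\sum_zw\Big(\frac zZ\Big)g_\by(x+z)\Big|.
\]
The function $z\mapsto w(z/Z)g_\by(x+z)\ue(-z\cdot\nabla\psi_\by(x))$ has derivatives of order $\gamma$ that are $O(Z^{-|\gamma|})$. For a good pair, the distance from $\nabla\psi_\by(x)$ to $\bZ^n$ is $\gg P^{1/48}/Z$. By Poisson summation, the sum over $z$ is then negligible.

To each remaining pair attach the box with corner $(x/P,\by/Y)$ and sides $1/P$ and $1/Y$ in the respective coordinates. These boxes do not overlap, they lie in a bounded region, and $\Psi\ll1/Y$ on them. Each value of $\by$ has weight at most $Y^{-jn}$ in $\bE_\by$. Apply Lemma \ref{lm:dim} to $F_d$, and Lemma \ref{lm:sublevel} with $D=d-1$ and $c=\rho/d$. The remaining pairs then contribute $\ll Y^{-\rho/d}\ll P^{-\rho/d^2}$ to the right-hand side in Lemma \ref{lm:diff}.
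\end{proof}

\section{Proof of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}

By Lemma \ref{lm:adm}, it suffices to show that $\alpha$ is $j$-admissible for a suitable $j$. Throughout this section, $j=d-\ell$ with $\ell\geq1$, the number $p$ is a prime in $(P^{1/d},2P^{1/d}]$, and
\[
H=\lfloor P/p^2\rfloor,\qquad L=\lceil P^{\ell+1}\rceil,\qquad M=p^{j+2}.
\]
We shall use the bounds
\begin{equation}\label{eq:sizes}
p^j\ll P,\qquad H^\nu\gg P^{\nu-2}\quad(1\leq\nu\leq d).
\end{equation}

\subsection{Additive characters: Theorem \ref{thm:A}}
Take $\ell=\lfloor k/2\rfloor-3$, so that $j<d-k/2+4$. By Dirichlet's theorem, there are coprime $a,r$ with $1\leq r\leq P^{d-k}$ and $|r\alpha-a|\leq P^{k-d}$. Since $\alpha\in\fm(k)$, we have $r>P^k$.

Suppose that $\|p^jh_1\cdots h_j\alpha-p^{-2}\|\geq1/L$ for all $1\leq h_1,\dots,h_j\leq H$. Lemma \ref{lm:Baker} then gives
\[
H^j\ll\sum_{l\leq L}\Big|\sum_{h_1,\dots,h_j\leq H}\ue(\alpha lp^jh_1\cdots h_j)\Big|.
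\]
As in Vaughan \cite{Vau}, we merge $l$ with some of the other variables. Put $j_1=\ell+4$ and $j_2=j-j_1=d-2\ell-4$, and set
\[
u=lp^jh_1\cdots h_{j_1},\qquad v=h_{j_1+1}\cdots h_j.
\]
The right-hand side above is a bilinear form as in Lemma \ref{lm:bilinear}, with $U=Lp^jH^{j_1}$ and $V=H^{j_2}$. By the divisor bound,
\[
\sum_u|\beta_u|^2\ll P^\varepsilon LH^{j_1},\qquad\sum_v|\gamma_v|^2\ll P^\varepsilon H^{j_2}.
\]
Squaring and dividing by $H^{2j}$, we obtain from \eqref{eq:sizes}
\begin{align*}
1&\ll P^\varepsilon\Big(\frac{L^2p^j}r+\frac{L^2p^j}{H^{j_2}}+\frac L{H^{j_1}}+\frac{Lr}{H^j}\Big)\\
&\ll P^\varepsilon\big(P^{2\ell+3-k}+P^{4\ell+9-d}+P^{-1}\big)\ll P^{-1+\varepsilon},
\end{align*}
since $2\ell\leq k-6$ and $2k<d$. This is false for large $P$. Hence \eqref{eq:adm} holds with some $b\equiv1\pmod{p^2}$, and Theorem \ref{thm:A} follows.

\subsection{Multiplicative characters: Theorem \ref{thm:B}}
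Take $\ell=\lfloor\kappa\rfloor-5$, so that $j<d-\kappa+6$. Choose coprime $a,r$ with $1\leq r\leq P^{d/2}$ such that $\tau=r\alpha-a$ satisfies $|\tau|\leq P^{-d/2}$. Since $\alpha\in\fm(k)$,
\begin{equation}\label{eq:either}
r>P^k\quad\text{or}\quad|\tau|>P^{k-d}.
\end{equation}
The integer $r$ has $O(1)$ prime factors exceeding $P^{1/d}$, so we may choose $p\nmid r$.

Put $N=MH^j$, so that $P^{j-1}\ll N\leq P^j$. Write $\tau=\varsigma|\tau|$ with $\varsigma=\pm1$, and define
\[
\tau_1=\max\Big(|\tau|,\frac r{NL}\Big),\qquad V=N\tau_1,\qquad T=\frac{VL}r\geq1.
\]
By \eqref{eq:either} and the bounds on $r$ and $\tau$,
\begin{equation}\label{eq:V}
P^4\leq P^{k-\ell-1}\ll V\leq P^{d/2-\ell},\qquad rT=VL\ll P^{d/2+1}.
\end{equation}

It is enough to find $q=h_1\cdots h_j$ with $1\leq h_\nu\leq H$, and a positive integer $v$, such that
\begin{equation}\label{eq:goal}
p\nmid v,\qquad aMq\equiv-\varsigma v\pmod r,\qquad\Big|\log\frac v{Mq\tau_1}\Big|\leq\frac1T.
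\end{equation}
Indeed, $b=(aMq+\varsigma v)/r$ is then an integer, and $p\nmid b$ because $p\mid M$. Also
\[
r(Mq\alpha-b)=\varsigma Mq(|\tau|-\tau_1)+\varsigma(Mq\tau_1-v)\ll\frac rL+\frac VT\ll\frac rL,
\]
which implies \eqref{eq:adm}.

We count the solutions of \eqref{eq:goal} by bounding one short Dirichlet polynomial pointwise and two long ones in mean square. This is a familiar device for finding smooth numbers in short intervals or progressions; compare \cite{So}. Fix smooth nonnegative functions as follows:
\begin{itemize}
\item $U$ is nonzero and supported in $[\frac12,1]$;
\item $U_1$ has compact support in $(0,\infty)$ and equals $1$ on $[2^{-j}/3,3]$;
\item $\omega$ is nonzero and supported in $[-1,1]$.
\end{itemize}
Write $\omega(x)=\int_\bR\widetilde\omega(t)\exp(itx)\ud t$, and put
\begin{align*}
D&=\sum_h\Lambda(h)\chi(h)h^{-it}U(h/H),\\
E&=\sum_{p\nmid v}\Lambda(v)\chi(v)v^{-it}U_1(v/V).
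\end{align*}
Since $(aM,r)=1$, orthogonality shows that
\[
\Sigma=\sum_{\chi\bmod r}\chi(-\varsigma aM)\int_\bR\widetilde\omega\Big(\frac tT\Big)(M\tau_1)^{-it}D^j\overline E\,\ud t
\]
is a weighted sum over solutions of \eqref{eq:goal}. We show that $\Sigma\neq0$.

Let $D_0,E_0$ be the main terms of $D,E$ given by Lemma \ref{lm:primes}. If $D^j\overline E$ is replaced by $D_0^j\overline{E_0}$, then $\Sigma$ becomes
\[
T\int_{(0,\infty)^{j+1}}\prod_{\nu\leq j}U\Big(\frac{x_\nu}H\Big)\cdot U_1\Big(\frac yV\Big)\omega\Big(T\log\frac y{Mx_1\cdots x_j\tau_1}\Big)\ud x\,\ud y\gg H^jV.
\]
Here we used that $Mx_1\cdots x_j\tau_1\in[2^{-j}V,V]$ on the support, so that the integral over $y$ is $\asymp V/T$.

In the remainder, the range $|t|>TP^\varepsilon$ is negligible. In the complementary range, Lemma \ref{lm:primes} gives
\[
D-D_0\ll HP^{-1/20},\qquad E-E_0\ll VP^{-1/20}.
\]
This uses \eqref{eq:V} and $H\gg P^{11/12}$, which holds since $d\geq24$. The omitted powers of $p$ contribute only $O(\log P)$ to $E$. Now write
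\[
D^j\overline E-D_0^j\overline{E_0}=D_0\big(D^{j-1}\overline E-D_0^{j-1}\overline{E_0}\big)+(D-D_0)D^{j-1}\overline E.
\]
We have $D\ll H$, $E\ll V$ and $D_0\ll\mathbf 1_{\chi=\chi_0}H(1+|t|)^{-2}$. Hence the first term contributes $O(H^jVP^{-1/20})$.

For the second term, put $j_1=d-2\ell-4$ and $j_2=\ell+3$, so that $j_1+j_2=j-1$. The Dirichlet polynomials $D^{j_1}$ and $D^{j_2}E$ have coefficients $O(P^\varepsilon)$ and lengths $O(H^{j_1})$ and $O(H^{j_2}V)$. By \eqref{eq:sizes}, \eqref{eq:V} and $\ell\leq d/4-5$,
\[
H^{j_1}\gg P^{d-2\ell-6}\gg rT,\qquad H^{j_2}V\gg LV=rT.
\]
By Cauchy's inequality and \eqref{eq:MVT}, the second term contributes
\[
\ll HP^{-1/20+\varepsilon}\cdot H^{j_1}\cdot H^{j_2}V=H^jVP^{-1/20+\varepsilon}.
\]
Thus $\Sigma\neq0$ for large $P$, and Theorem \ref{thm:B} follows.

\subsection{Jutila's covering: Theorem \ref{thm:C}}
Take $\ell=\lfloor(d-5)/2\rfloor$, so that $\ell+5\leq j\leq d/2+3$. Let $\cQ$ consist of the numbers $Mh_1\cdots h_j$, where the $h_\nu$ are primes in $(H/2,H]$. Put $Q=MH^j$ and $\delta=1/(LQ)$. Then $L\leq Q$ and $\Phi\gg MH^{2j}P^{-\varepsilon}$.

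Suppose that $|\alpha-b/q|\leq\delta$ with $q\in\cQ$ and $(b,q)=1$. Then $|q\alpha-b|\leq1/L$ and $p\nmid b$, so $\alpha$ is $j$-admissible at scale $P$. By Lemma \ref{lm:Jutila}, the other $\alpha\in[0,1]$ form a set of measure
\[
\ll P^\varepsilon\frac{Q^3L}{\Phi^2}\ll P^\varepsilon\frac{Lp^{3j+2}}{P^j}\ll P^{\ell+4-j+\varepsilon}\leq P^{-1+\varepsilon}.
\]

By the Borel--Cantelli lemma, almost every $\alpha$ is $j$-admissible at all large scales $2^\nu$. The same $p$, $h_1,\dots,h_j$ and $b$ work for $2^\nu\leq P<2^{\nu+1}$, with adjusted constants. Admissibility is $1$-periodic in $\alpha$ and does not involve $F$. This proves Theorem \ref{thm:C}.

\section{Proof of Theorem \ref{thm:D}}

\subsection{Setting up the circle method}
Write $n=n_1+n_2$. By Selberg's construction \cite{Vaa}, there are continuous integrable functions $K_\pm$ with
\[
K_-\leq\mathbf 1_{(-\eta,\eta)}\leq K_+,\qquad\int_\bR|K_\pm-\mathbf 1_{(-\eta,\eta)}|=P^{-2},
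\]
whose Fourier transforms are supported in $[-P^2,P^2]$. Thus $N(P;\mu,\eta)$ lies between the two integrals
\[
\int_{|\alpha|\leq P^2}S_F(\alpha)S_G(-\theta\alpha)\ue(-\alpha\mu)\widehat K_\pm(\alpha)\ud\alpha.
\]
Since $P^{-1}\leq\eta\leq1$, we have $\widehat K_\pm\ll\eta$. For $|\alpha|\leq P^{-1}$ we have $\widehat K_\pm(\alpha)=2\eta(1+O(P^{-1}))$.

\subsection{The main term}
Put $I_F(\tau)=\int_{\cB_1}\ue(\tau F(x))\ud x$, and define $I_G$ in the same way. Comparing the sum with the integral, we have
\begin{equation}\label{eq:SI}
S_F(\tau P^{-d})=P^{n_1}\big(I_F(\tau)+O((1+|\tau|)/P)\big),
\end{equation}
and likewise for $G$.

For large $|\tau|$, use \eqref{eq:SI} and Lemma \ref{lm:small} at the scale $|\tau|^4$ in place of $P$, with $u=1/4$. This gives $I_F(\tau)\ll|\tau|^{-3}$. By Fourier inversion, the density in the theorem exists and equals the continuous function
\[
\fJ(t)=\int_\bR I_F(\tau)I_G(-\theta\tau)\ue(-t\tau)\ud\tau.
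\]
By \eqref{eq:SI} and the decay of $I_F$, the range $|\alpha|\leq P^{1/4-d}$ contributes
\[
2\eta P^{n-d}\big(\fJ(\mu P^{-d})+O(P^{-1/2})\big).
\]

\subsection{Concluding Theorem \ref{thm:D}}
It remains to prove that
\begin{equation}\label{eq:rest}
S_F(\alpha)S_G(-\theta\alpha)\ll P^{n-d-3}\qquad(P^{1/4-d}<|\alpha|\leq P^2),
\end{equation}
since this range then contributes $O(\eta P^{n-d-1})$. For $|\alpha|\leq P^{-d/2}$, the bound follows from Lemma \ref{lm:small}, because
\[
\frac{\rho(F)}{d^22^{d/2+2}}\geq2^{d/4+6}>d+3.
\]

Now let $P^{-d/2}<|\alpha|\leq P^2$, and put $k=d/4-1$. We claim that $\alpha$ or $-\theta\alpha$ lies in $\fm(k)$. If not, there are integers $a_1,a_2$ and $1\leq r_1,r_2\leq P^k$ with
\[
|r_1\alpha-a_1|\leq P^{k-d},\qquad|r_2\theta\alpha-a_2|\leq P^{k-d}.
\]
The lower bound on $|\alpha|$ forces $a_1\neq0$. Hence
\[
1\leq|a_1r_2|\ll P^{d/2},\qquad|\theta a_1r_2-a_2r_1|\ll P^{2k-d}=P^{-d/2-2}.
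\]
Since $\theta$ has irrationality exponent $2$, we also have $\|\theta a_1r_2\|\gg|a_1r_2|^{-1-1/d}\gg P^{-d/2-1/2}$. This is a contradiction for large $P$, and the claim follows.

Theorem \ref{thm:B} therefore applies to one of the two sums, with $\sigma^{-1}=d\,2^{3d/4+7}$. It gives $\sigma\rho\geq2d>d+3$. Bounding the other sum trivially, we obtain \eqref{eq:rest}, and Theorem \ref{thm:D} is proved.

If $d\geq36$ and $\min(\rho(F),\rho(G))\geq d^2\,2^{7d/8+6}$, then Theorem \ref{thm:A} also gives $\sigma\rho\geq2d$ for this $k$. This proves the version stated in the introduction that does not use \cite{OA}.

\section{Remarks}\label{sec:remarks}

Our gain over \eqref{eq:Birch} grows with $k$ and disappears when $k$ is bounded. For the equation $F=0$, one must also treat the points $\alpha=a/r$, where $r$ is a prime of size, say, $P^{10}$. No integer of size $O(P)$ is divisible by $r$, so \eqref{eq:adm} forces $j\geq d-O(1)$ at such points. For this reason the present method alone does not improve Birch's theorem. In Theorem \ref{thm:D}, the Diophantine property of $\theta$ prevents $\alpha$ and $\theta\alpha$ from both being of this kind.

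The exponent $d/2$ in Theorem \ref{thm:C} is the limit of Lemma \ref{lm:adm}. Indeed, the $j$-admissible $\alpha\in[0,1]$ at scale $P$ form a set of measure $O(P^{2j-d})$. To lower $3d/4$ for an individual $\alpha$ by this method, one would need smooth denominators $q$ with $\|q\alpha\|<q^{-1/3-c}$ for some $c>0$, at the relevant scales.

Finally, suppose that $d\geq28$, that $\rho(F)\geq d^2\,2^{3d/4+8}$, and that $\theta$ has irrationality exponent $2$. For large $P$, we have $h\theta\in\fm(d/4-1)$ for all $1\leq h\leq P^{d/2}$. By Theorem \ref{thm:B} and the Erd\H os--Tur\'an inequality, the numbers $\theta F(x)$, with $x\in[1,P]^n\cap\bZ^n$, then have discrepancy $O(P^{-d/2})$ modulo $1$.

\end{document}
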